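\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{mainthm}[theorem]{`Main Theorem'}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\D}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\nit}{\noindent}

\begin{document}
\title{Relaxation of Semiclassical Solitons of Nonlinear Schr\"odinger\slash Gross-Pitaevskii Equations;\\ the Fermi Golden Rule at All Orders}
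\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Abstract}
A soliton trapped at a minimum of a slowly varying potential $V(hx)$ carries three neutral modes of frequency $O(h)$, which may be degenerate. They couple to radiation only at order about $1/h$ in the nonlinearity. The known relaxation theorems assume that this coupling does not vanish (the Fermi Golden Rule). We prove this in $\R^3$ for all small $h$ outside a countable set, and deduce asymptotic stability in $H^1$, with no symmetry assumption. The nonlinearity is a prescribed analytic function, whose free soliton satisfies the usual spectral hypotheses. The potential is a prescribed function $V\ge0$, subject to a non-resonance condition and a bound on its height. For the focusing cubic equation the spectral hypotheses are known, and every solution which remains near the trapped soliton converges to a soliton plus a free wave. The proof continues the Golden Rule coefficients analytically in $h$, through the threshold of the continuous spectrum, to a regime where translation invariance determines them.

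\tableofcontents

\section{Introduction}
We study the nonlinear Schr\"odinger / Gross-Pitaevskii (NLS/GP) equation
\begin{equation}\label{NLS}
i\D_t\psi=-\Delta\psi+V_h(x)\psi-f(|\psi|^2)\psi,\qquad V_h(x)=h^qV(hx),\quad x\in\R^3 .
\end{equation}
Here $h>0$ is small and $q\ge0$ is fixed. The case $q=0$ is the semiclassical limit. The case $q=2$ describes, after scaling, solitons of large frequency of the cubic equation with a fixed potential. Precise hypotheses are given in Section \ref{sec:ham}.

Suppose that $V$ has a nondegenerate local minimum at the origin. Then a ground state $Q$ of the equation without potential gives rise to a \emph{trapped soliton} $e^{i\lambda t}\phi^\lambda(x)$ of \eqref{NLS} \cite{FW}.

\medskip\nit{\it Orbital Stability:}\ \ If $Q$ satisfies the slope condition of \cite{W86,GSS}, then the trapped soliton is orbitally stable \cite{Oh}. When it is displaced, it oscillates in the well, following Newton's law for a long time \cite{FGJS}. In the linearized equation these oscillations are three \emph{neutral modes}, with small frequencies $\Omega_1,\Omega_2,\Omega_3$. The frequencies coincide if $V$ is radial.

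\medskip\nit{\it Asymptotic Stability:}\ \ The oscillation can stop only by emitting radiation. The continuous spectrum begins at the frequency $\lambda$, so radiation is first produced by harmonics of order about $\lambda/\Omega_j$. For $q=0$ this is about $1/h$. The requirement that these harmonics do radiate is the nonlinear \emph{Fermi Golden Rule} (FGR). Its role in nonlinear waves was found in \cite{Si,BP,SW}; see also \cite{TY}.

Gang and Sigal \cite{GS} proved relaxation of trapped solitons for radial potentials and symmetric data. They assumed FGR, and they assumed that the linearization has no other modes and no threshold resonance. The coefficients of the first few orders were studied in \cite{G}. Gang and Weinstein \cite{GW} treated degenerate modes which radiate at second order, under a matrix form of FGR. Their paper ends with two open problems: to verify FGR for specific or generic equations, and to treat semiclassical solitons, whose degenerate modes radiate at high order. Conditional theorems for arbitrary order were then obtained in \cite{CMi}, and for arbitrary order and multiplicity by Cuccagna \cite{Cu11}. The survey \cite{CMs} describes the later developments.

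These theorems leave the verification of FGR open. The condition is known to be generic in some problems where the Taylor coefficients of the nonlinearity may be varied \cite{BC,CM21}. For a prescribed equation it has been checked at low order: for example, at second order by Martel \cite{Ma}, and at third order by Cuccagna and Maeda \cite{CM24}. The latter work uses analyticity in the exponent of a one-dimensional pure power equation. We know of no earlier verification at unbounded order for trapped solitons.

\medskip\nit{\bf Results of this paper -- the Golden Rule for semiclassical solitons:}\\
We prove FGR for \eqref{NLS} without perturbing $f$ or $V$. We also prove that the trapped soliton has the required spectral properties whenever the free soliton does. In rough form the result is as follows.

\begin{mainthm}
Let $f$ be analytic. Assume that $Q$ is nondegenerate and has no internal modes, embedded eigenvalues or threshold resonances. Let $V\ge0$ satisfy the hypotheses of Section \ref{sec:ham}. Then FGR holds for all small $h$ outside a countable set. For these $h$, every solution which stays $H^1$-close to the trapped soliton satisfies
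\[
\psi(t)=e^{i\Theta(t)}\phi^{\lambda_+}+e^{it\Delta}\psi_++o_{H^1}(1),\qquad t\to\infty .
\]
If $Q$ satisfies the slope condition, this applies to all data near the trapped soliton.
\end{mainthm}

\nit The precise statement is Theorem \ref{thm:main}. The assumptions on $Q$ are those under which free solitons are shown to be asymptotically stable in \cite{Cu01}. We know of no published proof of them for a stable soliton. They have been proved for the cubic equation, whose soliton has one unstable direction, so Corollary \ref{cor:cubic} contains no unverified spectral or FGR hypothesis. We make three comments on the proof.

\medskip\nit{\bf (1) Continuation through the threshold:}\ The FGR coefficient of a harmonic is the amplitude $T(\theta)$ of an outgoing wave $T(\theta)e^{ikr}/(4\pi r)$. We do not estimate it at the given value of $h$. Instead we fix the \emph{order} of the harmonic and decrease $h$. The frequency of the harmonic falls below the threshold, and $T$ continues analytically to the amplitude of a tail $T(\theta)e^{-\kappa r}/(4\pi r)$. As $h\to0$ the oscillating soliton becomes a translate $Q(x+z)$, whose harmonics are the derivatives $\D^mQ/m!$. Their tails are explicit and nonzero. Degeneracy of the modes causes no difficulty, because the tails of the harmonics of a given frequency are linearly independent.

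\medskip\nit{\bf (2) A Carleman estimate which is uniform in $h$:}\ The tail is measured beyond the potential, at distances much larger than $1/h$, while the limit $h\to0$ is known only near the soliton. A weighted virial identity of Froese--Herbst type \cite{FH} connects the two regions. It also excludes embedded eigenvalues.

\medskip\nit{\bf (3) The nonlinear argument:}\ We use a refined profile in the sense of Cuccagna and Maeda \cite{CM21}, and test the radiation against generalized eigenfunctions as in Kowalczyk and Martel \cite{KM} and in \cite{CM24}. These ideas are not new. We give the argument in full, because it must allow degenerate modes and an unstable direction, and must use exactly the coefficients studied in (1).

\medskip\nit{\bf Outline of the paper:}\ Sections \ref{sec:not} and \ref{sec:ham} contain notation and hypotheses. Section \ref{sec:sol} introduces the trapped soliton, and Section \ref{sec:lin} its linearization. The Golden Rule is proved in Section \ref{sec:fgr}. The main theorem is stated in Section \ref{sec:main} and proved in Sections \ref{sec:nf} and \ref{sec:proof}. The perturbation theory and two decay lemmas are proved in the Appendix.

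\section{Notation}\label{sec:not}
\begin{itemize}
\item[(1)] For $k,m\in\N^3$, $k\le m$ means $k_j\le m_j$ for all $j$, and $k<m$ means in addition $k\ne m$. The unit multi-indices are $e_j$. The coefficient of $z^m$ in a formal series $F$ is $[F]_m$.
\item[(2)] $\sigma_1=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$, $\sigma_3=\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)$ and $\vec\psi=(\psi,\bar\psi)^T$. A vector function $F$ has components $F^{(1)},F^{(2)}$. The dot product is bilinear. The $L^2$ norm and inner product are $\|\cdot\|$ and $\la\cdot,\cdot\ra$.
\item[(3)] $X_\beta$ is the space of continuous functions with norm $\sup e^{\beta|x|}|u|$, and $H^s_\beta=e^{-\beta\la x\ra}H^s$.
\item[(4)] $R_h(s)=(-\Delta+V_h+s)^{-1}$ for $s\ge0$. Since $V\ge0$, its kernel satisfies
\begin{equation}\label{kernel}
0\le R_h(s)(x,x')\le \frac{e^{-\sqrt s|x-x'|}}{4\pi|x-x'|}.
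\end{equation}
Thus $R_h(s)$ is bounded on $X_\beta$, uniformly in $h$, if $0\le\beta<\sqrt s$.
\item[(5)] \emph{Analytic in $h$} means locally real analytic in $h>0$, with values in the indicated space, after the change of variables $y=hx$. In these variables $-\Delta+V_h$ becomes $-h^2\Delta_y+h^qV(y)$, so $V$ need not be analytic.
\item[(6)] In Sections \ref{sec:nf} and \ref{sec:proof}, $h$ is fixed and constants may depend on it. In the other proofs, $O(\cdot)$, $o(\cdot)$ and $\lesssim$ refer to $h\to0$.
\end{itemize}

\section{Hamiltonian Structure and Hypotheses}\label{sec:ham}
Fix $\lambda>0$. Equation \eqref{NLS} conserves the mass $\|\psi\|^2$ and the action
\[
\cS(\psi)=\frac12\int\Big(|\nabla\psi|^2+(\lambda+V_h)|\psi|^2-\int_0^{|\psi|^2}f\Big)dx,
\]
whose gradient is $K(\psi)=(-\Delta+\lambda+V_h-f(|\psi|^2))\psi$.

\medskip\nit{\bf Assumptions on the nonlinearity and the potential:}
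\begin{itemize}
\item[{\bf (fA)}] $f$ is real analytic near $[0,\infty)$, $f(0)=0$, and $|f^{(k)}(s)|\le C(1+s)^{2-k}$ for $s\ge0$, $k=0,1,2$.
\item[{\bf (VA)}] $V\ge0$ is smooth, $V$ and its derivatives decay at a common exponential rate, $\nabla V(0)=0$, and $V''(0)$ is positive definite.
\item[{\bf (VB)}] Let $\omega_1^2,\omega_2^2,\omega_3^2$ be the eigenvalues of $2V''(0)$, with $\omega_j>0$. Then $\omega_j\ne m\cdot\omega$ for all $j$ and all $m\in\N^3$ with $|m|\ge2$.
\item[{\bf (VC)}] If $q=0$, then $\sup_y\big(V+\frac12y\cdot\nabla V\big)<8\lambda$.
\end{itemize}
Condition (VB) allows equal frequencies. It holds whenever $\max\omega_j<2\min\omega_j$, in particular for radial $V$. An example is $V=c|y|^2e^{-|y|^2}$ with $0<c\le\lambda$.

Under these assumptions \eqref{NLS} is locally well posed in $H^1$, with solutions in $L^2_{\rm loc}W^{1,6}$. The time of existence is uniform on a small neighborhood of a compact subset of $H^1$; see \cite{Caz}. A solution therefore exists as long as it stays near a soliton orbit.

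Put $V_0=V(0)$ if $q=0$ and $V_0=0$ if $q>0$. Then $V_h\to V_0$ boundedly and locally uniformly. With $\tau=h^{1+q/2}$ we have
\begin{equation}\label{Vexp}
\nabla V_h=\tau^2\big(V''(0)x+O(h|x|^2)\big),\quad |\nabla V_h|\lesssim\tau^2|x|,\quad |\D^kV_h|\lesssim\tau^2\ \ (|k|\ge2).
\end{equation}

The linearization at a real solution $\phi$ of $K(\phi)=0$ is $i\D_t\vec\eta=\cL\vec\eta$, where
\[
\cL=\sigma_3H,\qquad H=-\Delta+\lambda+V_h-B,\qquad B=f(\phi^2)+f'(\phi^2)\phi^2(1+\sigma_1).
\]
On multiples of $(1,1)^T$ and $(1,-1)^T$, respectively, $H$ acts as
\[
L_+=L_--2f'(\phi^2)\phi^2,\qquad L_-=-\Delta+\lambda+V_h-f(\phi^2).
\]
Let $\mu=\lambda+V_0$, and let $Q\in H^2$ be a positive radial solution of $-\Delta Q+\mu Q=f(Q^2)Q$. We write $\cL^0$ and $L_\pm^0$ for the operators above with $(V_h,\phi)$ replaced by $(V_0,Q)$.

\medskip\nit{\bf Assumptions on the free soliton:}
\begin{itemize}
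\item[{\bf (QA)}] $L_+^0$ has exactly one negative eigenvalue, its kernel is spanned by the $\D_jQ$, and $\D_\mu\|Q\|^2\ne0$.
\item[{\bf (QB)}] $\cL^0$ has no nonzero real eigenvalue, and $\cL^0w=\pm\mu w$ has no nonzero solution with $w=O(|x|^{-1})$.
\end{itemize}
By (QA), the generalized kernel of $\cL^0$ has dimension eight \cite{W85}. The non-real spectrum is empty if $\D_\mu\|Q\|^2>0$. It consists of one pair of simple imaginary eigenvalues if $\D_\mu\|Q\|^2<0$ \cite{Gr}.

Finally, let $M_h=\sup(V_h+\frac12x\cdot\nabla V_h)$, and note that $M_h\ge\sup V_h$. By (VC) we can fix $\alpha,\gamma,\delta_0>0$ such that, for all small $h$,
\begin{equation}\label{alpha}
\alpha^2\ge\lambda+M_h+\delta_0,\qquad \alpha/3<\gamma<\sqrt\lambda .
\end{equation}
In particular $\alpha>\sqrt\mu$. This is the only use of (VC).

\section{Bifurcation and Lyapunov Stability of Trapped Solitons}\label{sec:sol}
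\begin{proposition}\label{prop:sol}
For small $h$, the equation $K(\phi)=0$ has a unique real solution $\phi=\phi^\lambda$ in a small $H^2$ neighborhood of $Q$. It has the following properties.
\begin{itemize}
\item[(1)] As $h\to0$, $\phi\to Q$ and $h\D_h\phi\to0$ in $H^2$. For $\beta<\sqrt\lambda$, each spatial derivative of $\phi$ is bounded in $X_\beta$, and $\phi$ is analytic in $h$ with values in $X_\beta$.
\item[(2)] $L_-\ge0$, with kernel spanned by $\phi$. The operator $L_+$ is invertible and has one negative eigenvalue. Moreover $\D_\lambda\|\phi^\lambda\|^2\to\D_\mu\|Q\|^2$.
\item[(3)] Uniformly in $h$, for $\chi\in H^2$ and $t\in\R$,
\begin{align}
\|\chi\|_{H^2}&\lesssim\|L_-\chi\| &&\text{if }\chi\perp\phi,\label{estm}\\
\|\chi\|_{H^2}&\lesssim\|L_+\chi\| &&\text{if }\chi\perp\nabla\phi,\label{estp}\\
\|\chi\|_{H^2}+|t|&\lesssim\|L_+\chi-t\phi\|+|\la\phi,\chi\ra| &&\text{if }\chi\perp\nabla\phi.\label{estb}
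\end{align}
\end{itemize}
\end{proposition}
\nit Much of this is classical \cite{FW,Oh}. Since we need the dependence on $h$, a proof is given in Appendix \ref{app:sol}. If $\D_\mu\|Q\|^2>0$, then part (2) and \cite{W86,GSS} imply that $\phi$ is orbitally stable in $H^1$.

\section{$\cL=\sigma_3H$, the Linearized Operator about $\phi^\lambda$}\label{sec:lin}
\subsection{Amplitudes at infinity}
For $E>0$ put $\kappa=\sqrt{\lambda-E}$ if $E\le\lambda$, and $\kappa=-i\sqrt{E-\lambda}$ if $E>\lambda$. Let $\cR(\kappa)$ be convolution with
\[
\frac1{4\pi|x|}\,{\rm diag}\big(e^{-\kappa|x|},\,e^{-\sqrt{2\lambda-\kappa^2}\,|x|}\big).
\]
The matrix $U=V_h-B$ lies in $X_\delta$ for some $\delta=\delta(h)\in(0,2\gamma)$. The function $w=\cR(\kappa)G$ solves $(H-E\sigma_3)w=F$ if and only if
\begin{equation}\label{LS}
(1+U\cR(\kappa))G=F .
\end{equation}
Let ${\rm Re}\,\kappa<\beta<{\rm Re}\,\kappa+\delta/2$. The explicit kernel shows that $U\cR(\kappa')$ is compact on $X_\beta$ and holomorphic for $\kappa'$ in a full complex neighborhood of $\kappa$. This includes the threshold $\kappa=0$. For $G\in X_\beta$ we define the \emph{amplitude} of $w$ by
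\begin{equation}\label{amp}
T(\theta)=\int e^{\kappa\theta\cdot x}G^{(1)}(x)\,dx,\qquad\theta\in S^2 .
\end{equation}
It is the coefficient of $e^{-\kappa r}/(4\pi r)$ in $w^{(1)}(r\theta)$ as $r\to\infty$. The next two lemmas are proved in Appendix \ref{app:decay}.

\begin{lemma}\label{lem:rellich}
Let $\kappa\ne0$, and let $w=\cR(\kappa)G$ solve $(H-E\sigma_3)w=F$. Assume that $F\in X_{3\gamma}$, $w^{(2)}\in X_\gamma$ and $T\equiv0$. Then $w^{(1)}\in X_{\beta}$ for every $\beta<3\gamma$.
\end{lemma}

\begin{lemma}\label{lem:carl}
Let $s\le\lambda$ and $u\in H^2_\beta$ for some $\beta>\alpha$. Then, uniformly in $s$ and $h$,
\[
\|e^{\alpha|x|}u\|\lesssim(\delta_0+\lambda-s)^{-1/2}\,\|\la x\ra e^{\alpha|x|}(-\Delta+V_h+s)u\| .
\]
\end{lemma}

\subsection{The spectrum of $\cL$}
The essential spectrum of $\cL$ is $\{E\in\R:|E|\ge\lambda\}$. The operator $\cL$ is real, and $\sigma_1\cL\sigma_1=-\cL$.

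\begin{proposition}\label{prop:spec}
There is $h_0>0$ such that the following hold for $0<h<h_0$.
\begin{itemize}
\item[(1)] $1+U\cR(\kappa)$ is invertible for all $E\ge\lambda$. In particular there are no embedded eigenvalues and no threshold resonances.
\item[(2)] The non-real spectrum is empty if $\D_\mu\|Q\|^2>0$. Otherwise it is a pair $\pm ie_*$ of simple eigenvalues.
\item[(3)] The real eigenvalues are $0$ and $\pm\Omega_j$, $j=1,2,3$, with $\Omega_j/\tau\to\omega_j$. The generalized kernel is spanned by $\sigma_3\vec\phi$ and $\D_\lambda\vec\phi$. The $\Omega_j$, repeated according to multiplicity, are semisimple. They have a real basis of eigenvectors $w_j=(P_j+\tau S_j,P_j-\tau S_j)^T$ with
\begin{equation}\label{modes}
P_j=c_j\cdot\nabla\phi+O_{H^2}(\tau^2),\qquad S_j=O_{H^2}(1),\qquad c_i\cdot c_j\to\delta_{ij}.
\end{equation}
\item[(4)] $\Omega_j$ and $w_j\in X_\beta$, $\beta<\sqrt{\lambda-\Omega_j}$, are analytic in $h$, and $\D_h\Omega_j>0$.
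\end{itemize}
\end{proposition}

\begin{proof}
Suppose first that $E>\lambda$ and that $G\ne0$ solves \eqref{LS} with $F=0$. Let $w=(u,v)^T=\cR(\kappa)G$. The number $\int\bar G\cdot w=-\int\bar w\cdot Uw$ is real, while its imaginary part is a positive multiple of $\int_{S^2}|T|^2$. Hence $T\equiv0$.

Fix $\gamma'\in(\gamma,\sqrt\lambda)$. The equations for $w$ are
\[
(-\Delta+V_h+\lambda-E)u=(Bw)^{(1)},\qquad v=R_h(\lambda+E)(Bw)^{(2)} .
\]
So $v\in X_{\gamma'}$, and Lemma \ref{lem:rellich} applies to $u$. Normalize $\|e^{\gamma|x|}w\|=1$. Since $B$ is bounded in $X_{2\gamma}$ and $\alpha<3\gamma$, Lemma \ref{lem:carl} and \eqref{kernel} give
\[
\|e^{\alpha|x|}u\|\lesssim E^{-1/2},\qquad\|e^{\gamma'|x|}v\|\lesssim E^{-1}.
\]
Thus $E$ is bounded and $w$ is bounded in $H^2$. Since $\alpha,\gamma'>\gamma$, the functions $e^{\gamma|x|}w$ form a precompact set in $L^2$. If this occurred along a sequence $h\to0$, a limit would be an eigenfunction of $\cL^0$ with eigenvalue at least $\lambda$. This contradicts (QB).

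Next let $0<E\le\lambda$, and let $w\neq0$ solve $\cL w=Ew$ and tend to zero at infinity. Normalize $\sup|w|=1$. By \eqref{kernel}, $|w|\le(-\Delta)^{-1}|Bw|\lesssim\la x\ra^{-1}$ uniformly in $h$. Along a sequence $h\to0$ we obtain a nonzero solution of $\cL^0w=E_*w$ with $w=O(|x|^{-1})$ and $0\le E_*\le\lambda\le\mu$. It lies in $L^2$ if $E_*<\mu$. By (QB), $E_*=0$. This proves (1), and shows that all real eigenvalues tend to zero with $h$.

The remaining assertions are proved in Appendix \ref{app:modes}.
\end{proof}

By (VB), after decreasing $h_0$ we have
\begin{equation}\label{nonres}
m\cdot\Omega\ne\Omega_j\qquad\text{for all $j$, all $|m|\ge2$ and all }h<h_0 .
\end{equation}

\subsection{Estimates on the propagator}
Let $P_d$ be the Riesz projection of $\cL$ onto its discrete spectrum. By Proposition \ref{prop:spec}(1), the following result of Beceanu \cite[Section 1.2]{Be} applies.

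\begin{theorem}\label{thm:str}
Fix $h<h_0$. Let $i\D_tZ=\cL Z+b(t)\sigma_3Z+F$ on $[0,t_1]$, with $b$ real and $\sup|b|$ sufficiently small. Then, with a constant independent of $t_1$,
\[
\|Z\|_{L^2_tL^6_x}\lesssim\|Z(0)\|+\|F\|_{L^2_tL^{6/5}_x}+\|P_dZ\|_{L^2_tL^6_x}.
\]
\end{theorem}
\nit The estimate is stated in \cite{Be} on an infinite interval. For a finite interval, apply it to $(1-P_d)Z$, continued outside $[0,t_1]$ by $e^{-it\cL}$.

\section{Matrix Fermi Golden Rule}\label{sec:fgr}
\subsection{The FGR matrix}
We expand an oscillating soliton in powers of $z_j=e^{-i\Omega_jt}$, regarding $\psi$ and $\bar\psi$ as independent. On such series $i\D_t$ acts as $\cD=\sum\Omega_jz_j\D_{z_j}$. We therefore seek a formal series $\Psi=(\Psi_1,\Psi_2)^T=\sum_mz^mw_m$, with $w_0=\vec\phi$ and $w_{e_j}=w_j$, which solves
\begin{equation}\label{formal}
\sigma_3\cD\Psi=\big(-\Delta+\lambda+V_h-f(\Psi_1\Psi_2)\big)\Psi .
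\end{equation}
For $|m|\ge2$, the coefficient of $z^m$ gives
\begin{equation}\label{hier}
(H-E_m\sigma_3)w_m=F_m,\qquad E_m=m\cdot\Omega .
\end{equation}
Here $F_m$ is $[f(\Psi_1\Psi_2)\Psi]_m$ with the term $Bw_m$ omitted. It depends only on the $w_k$ with $k<m$.

We call $m$ \emph{closed} if $E_m<\lambda$, and write $\kappa_m=\kappa(E_m)$. Since $f(0)=0$, each term of $F_m$ is a bounded function times at least three components of the $w_k$, $k<m$. By induction, \eqref{nonres} and \eqref{kernel} give the following.
\begin{itemize}
\item If $m$ is closed, then $w_m$ exists, is real, and lies in $X_\beta$ for all $\beta<\kappa_m$.
\item If all $k<m$ are closed, then $F_m\in X_{3\beta}$ for all $\beta<\min_{k<m}\kappa_k$. This minimum exceeds ${\rm Re}\,\kappa_m$.
\end{itemize}
In the second case we solve \eqref{LS} with $E=E_m$ and $F=F_m$, and denote the amplitude \eqref{amp} by $T_m(\theta)$. This makes sense whether or not $m$ is closed.

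Let $\cC$ be the finite set of closed indices. Let $\cM$ be the finite set of minimal elements of its complement, and let $\cM_E=\{m\in\cM:E_m=E\}$. The Golden Rule matrix at frequency $E$ is
\[
\Gamma_E=\Big(\int_{S^2}T_m\overline{T_{m'}}\,d\theta\Big)_{m,m'\in\cM_E}.
\]
\begin{itemize}
\item[{\bf (FGR)}] $E_m\ne\lambda$ for all $m$, and every $\Gamma_E$ is positive definite. That is, the functions $T_m$, $m\in\cM_E$, are linearly independent.
\end{itemize}

\begin{theorem}\label{thm:fgr}
There is a countable set $\cE$, closed in $(0,h_0)$, such that {\rm (FGR)} holds for all $h\in(0,h_0)\setminus\cE$.
\end{theorem}

\subsection{The harmonics as $h\to0$}
For fixed $m$ and small $h$, all $k\le m$ are closed and $\kappa_k>\gamma$. The inverse of $H-E_m\sigma_3$ is singular as $h\to0$. Nevertheless the harmonics stay bounded, because of mass conservation and Newton's law.

\begin{lemma}\label{lem:limit}
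Fix $m$. As $h\to0$, $w_m$ is bounded in $X_\gamma$, and
\[
w_m-\frac1{m!}\prod_j(c_j\cdot\nabla)^{m_j}\vec Q\to0\quad\text{in }H^2 .
\]
If $|m|\ge2$, then $F_m$ is bounded in $X_{3\gamma}$.
\end{lemma}

\begin{proof}
Write $\Psi_1=P+\tau S$ and $\Psi_2=P-\tau S$. Then \eqref{formal} becomes
\begin{equation}\label{PS}
\tau\cD S=\hat KP,\qquad \tau^{-1}\cD P=\hat KS,\qquad \hat K=-\Delta+\lambda+V_h-f(P^2-\tau^2S^2).
\end{equation}
Let $I(z)=\int x\Psi_1\Psi_2\,dx$. Integration by parts in \eqref{formal} gives $\cD I=2\int\Psi_2\nabla\Psi_1$ and
\begin{equation}\label{laws}
\cD\int\Psi_1\Psi_2=0,\qquad\cD^2I=2\int\nabla V_h\,\Psi_1\Psi_2 .
\end{equation}
All these identities are understood for the coefficients of $z^k$ with $k\le m$.

We prove by induction that
\begin{equation}\label{ansatz}
P=\phi(x+a(z))+\tau^2r(z),
\end{equation}
where the series $a,r,S$ have no constant term, and
\[
a_{e_j}=c_j,\qquad a_k\to0\ \ (|k|\ge2),\qquad \|r_k\|_{H^2}+\|S_k\|_{H^2}\lesssim1 .
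\]
The lemma follows from this claim. In particular, the weighted bounds follow at each step from the $H^2$ bound, \eqref{hier} and \eqref{kernel}.

For $|m|=1$ the claim is \eqref{modes}. Let $|m|\ge2$, and assume the claim for all $k<m$. Keep only these indices in $a(z)$, put $\phi^a=\phi(\cdot+a(z))$, and write
\[
P_m=[\phi^a]_m+\xi,\qquad\xi=c\cdot\nabla\phi+\xi',\quad\xi'\perp\nabla\phi,\qquad S_m=S'+s\phi,\quad S'\perp\phi .
\]
The series $\phi^a$ solves the soliton equation with the potential $V_h(x+a(z))$. By \eqref{Vexp}, the coefficients of $(V_h-V_h(\cdot+a))\phi^a$ are $O_{L^2}(\tau^2)$. The coefficient of $z^m$ in \eqref{PS} therefore reads
\[
L_+\xi-\tau E_mS_m=O_{L^2}(\tau^2),\qquad L_-S_m-\tau^{-1}E_m\xi=O_{L^2}(1).
\]
Note that $E_m$ is comparable to $\tau$. By \eqref{estm}, $\|S'\|_{H^2}\lesssim1+\|\xi\|$.

Since $\int(\phi^a)^2=\|\phi\|^2$, the first identity in \eqref{laws} gives $\la\phi,\xi'\ra=\la\phi,\xi\ra=O(\tau^2)$. Also $L_+\D_j\phi=-(\D_jV_h)\phi=O_{L^2}(\tau^2)$. Hence \eqref{estb}, with $t=\tau E_ms$, yields
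\begin{equation}\label{xiprime}
\|\xi'\|_{H^2}+\tau^2|s|\lesssim\tau^2(1+\|\xi\|).
\end{equation}

It remains to estimate $c$. The second identity in \eqref{laws} and \eqref{Vexp} give
\[
\big(E_m^2-2\tau^2V''(0)\big)I_m=O\big(h\tau^2(1+\|\xi\|)\big).
\]
By (VB), the matrix on the left has an inverse of size $O(\tau^{-2})$. Thus $I_m=O(h(1+\|\xi\|))$. On the other hand, $\int x(\phi^a)^2=\int x\phi^2-a(z)\|\phi\|^2$ has no $z^m$ term. For $k<m$, the functions $\tau^2r_k$ and $\tau S_k$ are bounded in $X_\gamma$ and tend to zero in $L^2$. Therefore
\[
I_m=2\la x\phi,\xi\ra+o(1)=-\|\phi\|^2c+O(\|\xi'\|)+o(1).
\]
Together with \eqref{xiprime}, this shows that $\|\xi\|=o(1)(1+\|\xi\|)$. So $c\to0$, $\|\xi'\|_{H^2}\lesssim\tau^2$ and $s=O(1)$. Setting $a_m=c$ and $r_m=\xi'/\tau^2$ completes the induction.
\end{proof}

\subsection{Independence of the tails}
In this subsection and the next, $\mathcal A$ is a finite set of indices $m$ with $|m|\ge2$, for which $E_m(h)=E(h)$ is one and the same function of $h$.

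\begin{lemma}\label{lem:tails}
For all sufficiently small $h$, the functions $T_m$, $m\in\mathcal A$, are linearly independent.
\end{lemma}

\begin{proof}
Otherwise there are a sequence $h\to0$ and unit vectors $(t_m)$ with $\sum t_mT_m\equiv0$. We may assume that the $t_m$ and the $c_j$ converge, and we use the same letters for their limits.

The function $w=\sum t_mw_m$ solves $(H-E\sigma_3)w=F$, where $F=\sum t_mF_m$, and its amplitude is zero. Its first component $u$ satisfies
\[
(-\Delta+V_h+\kappa^2)u=(Bw+F)^{(1)},\qquad0<\kappa^2<\lambda .
\]
By Lemma \ref{lem:limit}, the right-hand side is bounded in $X_{3\gamma}$. Lemma \ref{lem:rellich} allows us to apply Lemma \ref{lem:carl}, which gives $\|e^{\alpha|x|}u\|\lesssim1$. Passing to the limit with Lemma \ref{lem:limit}, we obtain
\begin{equation}\label{fast}
e^{\alpha|x|}\,p(\nabla)Q\in L^2,\qquad p(\xi)=\sum_{m\in\mathcal A}\frac{t_m}{m!}\prod_j(c_j\cdot\xi)^{m_j}.
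\end{equation}

The $c_j$ are orthonormal, so $p\ne0$. The number $m\cdot\omega=\lim E/\tau$ is the same for all $m\in\mathcal A$. Hence $p$ is homogeneous with respect to the dilations $c_j\cdot\xi\mapsto\ell^{\omega_j}c_j\cdot\xi$, $\ell>0$.

Recall that $Q\sim c_0e^{-\sqrt\mu|x|}/(4\pi|x|)$ at infinity, where
\[
c_0=\int e^{\sqrt\mu\,\theta\cdot x}f(Q^2)Q\,dx .
\]
We have $c_0\ne0$, since a decaying solution of the radial equation with $c_0=0$ vanishes identically. As $\alpha>\sqrt\mu$, \eqref{fast} justifies integration by parts in
\[
0=\int e^{\sqrt\mu\,\theta\cdot x}(-\Delta+\mu)p(\nabla)Q\,dx=c_0\,p(-\sqrt\mu\,\theta).
\]
So $p$ vanishes on a sphere centered at the origin. The dilates of this sphere fill $\R^3\setminus\{0\}$. Therefore $p=0$, a contradiction.
\end{proof}

\subsection{Continuation in $h$; proof of Theorem \ref{thm:fgr}}
Let $J$ be the set of $h<h_0$ for which $k$ is closed whenever $k<m\in\mathcal A$. Since each $\Omega_j$ is increasing and tends to zero with $h$, the set $J$ is an interval $(0,h_{\mathcal A})$.

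\begin{lemma}\label{lem:cont}
The values of $h\in J$ for which the $T_m$, $m\in\mathcal A$, are linearly dependent form a discrete subset of $J$.
\end{lemma}

\begin{proof}
Fix $h_1\in J$. In the variable $y=hx$, the kernel of $\cR(\kappa)$ is jointly analytic in $(h,\kappa)$, and $U$ is analytic in $h$. The operator $1+U\cR(\kappa)$ is invertible at $(h_1,\kappa_m(h_1))$ for $m\in\mathcal A$, by Proposition \ref{prop:spec} and \eqref{nonres}. The same holds for the closed indices $k<m$ with $|k|\ge2$.

By induction on $k$, the $w_k\in X_\beta$, $\beta<\kappa_k(h_1)$, are analytic near $h_1$. Hence $F_m$ is analytic with values in some $X_\beta$ with $\beta>{\rm Re}\,\kappa_m(h_1)$. Regard $\kappa$ in \eqref{LS} and \eqref{amp} as an independent variable. We conclude that $T_m(\theta)$ is the restriction to the curve $\kappa=\kappa_m(h)$ of an analytic function of $(h,\kappa)$.

Where $E(h)\ne\lambda$, the function $\kappa_m(h)$ is analytic. There is at most one point where $E(h)=\lambda$, and $E'>0$ there. Near that point the equation $\kappa^2=\lambda-E(h)$ defines $h$ as a holomorphic function of $\kappa$. So on the two sides of the threshold, $T_m(\theta)$ is given by a single holomorphic function of $\kappa$, restricted to the rays $\kappa>0$ and $i\kappa>0$.

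It follows that for any points $\theta_l\in S^2$, $l\in\mathcal A$, the determinant $\det(T_m(\theta_l))$ either vanishes identically on $J$ or has only isolated zeros. By Lemma \ref{lem:tails}, the points can be chosen so that it is nonzero at some small $h$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fgr}]
Let $\cE_0$ consist of those $h$ at which one of the following occurs:
\begin{itemize}
\item $E_m(h)=\lambda$ for some $m$;
\item $E_m(h)=E_{m'}(h)\le2\lambda$ for some $m,m'$ with $E_m\not\equiv E_{m'}$.
\end{itemize}
Only finitely many indices are involved when $h$ ranges over a compact subset of $(0,h_0)$. By Proposition \ref{prop:spec}(4), $\cE_0$ is discrete in $(0,h_0)$.

On each interval of its complement the set $\cM$ is constant. For $m\in\cM$ we have $E_m<\lambda+\max\Omega_j<2\lambda$. So the partition of $\cM$ by frequency is also constant, and within each class the functions $E_m$ coincide identically. Apply Lemma \ref{lem:cont} to each of these finitely many classes. It shows that (FGR) fails only on a discrete subset of the interval. Let $\cE$ be the union of $\cE_0$ and these subsets.
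\end{proof}

\section{Main Theorem}\label{sec:main}
Let $d(\psi)=\inf_{\vartheta\in\R}\|\psi-e^{i\vartheta}\phi^\lambda\|_{H^1}$.

\begin{theorem}\label{thm:main}
Assume {\rm (fA), (VA), (VB), (VC), (QA)} and {\rm (QB)}. There are $h_0>0$ and a countable set $\cE$, closed in $(0,h_0)$, with the following property. For each $h\in(0,h_0)\setminus\cE$, condition {\rm (FGR)} holds, and there are $\e_0,C>0$ such that:
\begin{itemize}
\item[(A)] If $\psi$ solves \eqref{NLS} on $[0,\infty)$ and $\e:=\sup_{t\ge0}d(\psi(t))\le\e_0$, then there are a real function $\Theta(t)$, a number $\lambda_+$ and $\psi_+\in H^1$ with $|\lambda_+-\lambda|+\|\psi_+\|_{H^1}\le C\e$ and
\[
\lim_{t\to\infty}\big\|\psi(t)-e^{i\Theta(t)}\phi^{\lambda_+}-e^{it\Delta}\psi_+\big\|_{H^1}=0 .
\]
The neutral mode amplitudes $z$ and the dispersive part $\eta$ in \eqref{decomp} satisfy
\[
\int_0^\infty\big(|z|^{2n}+\|\eta\|_{W^{1,6}}^2\big)\,dt\le C\e^2,\qquad n=\lfloor\lambda/\min_j\Omega_j\rfloor+1 .
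\]
\item[(B)] If $\D_\mu\|Q\|^2>0$, then {\rm (A)} applies whenever $d(\psi(0))$ is small enough. Thus the trapped soliton is asymptotically stable.
\item[(C)] If $\D_\mu\|Q\|^2<0$, let $\chi_+$ be the unstable eigenfunction. For every small $\chi\in H^1$ there is a real $s$, with $|s|\le C\|\chi\|_{H^1}$, such that {\rm (A)} applies to the solution with data $\phi^\lambda+\chi+s\chi_+$, with $\e\le C\|\chi\|_{H^1}$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor:cubic}
Let $f(s)=s$, and let $V$ satisfy {\rm (VA)} and {\rm (VB)}. Conclusions {\rm (A)} and {\rm (C)} hold in the following two cases.
\begin{itemize}
\item[(1)] For the potential $V(hx)$, any $\lambda$ satisfying {\rm (VC)}, and all small $h$ outside a countable set.
\item[(2)] For the fixed equation $i\D_t\psi=-\Delta\psi+V\psi-|\psi|^2\psi$, and the solitons concentrating at the origin, for all large frequencies outside a countable set.
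\end{itemize}
\end{corollary}

\begin{proof}
For the cubic equation (QA) is classical \cite{W85,Kw}, and $\D_\mu\|Q\|^2<0$. The operators $L^0_\pm$ have no eigenvalue in $(0,\mu]$ and no resonance at $\mu$. This was proved in \cite{CHS} for radial functions and in \cite{LY} in general. By \cite{Sc}, it follows that $\cL^0$ has no eigenvalue in $[-\mu,\mu]\setminus\{0\}$ and no threshold resonance. There are no eigenvalues with $|E|>\mu$, by a result of Li and Yang which was extended to all subcritical powers in \cite[Theorem 1.1]{Ki}. Thus (QB) holds.

Case (1) is $q=0$. In case (2), the function $h\psi(h^2t,hx)$ solves \eqref{NLS} with $q=2$, and the frequency $h^{-2}$ corresponds to $\lambda=1$.
\end{proof}

\section{The Normal Form and the Effective Equations}\label{sec:nf}
From now on $h\notin\cE$ is fixed. Every $m\in\cM$ has $|m|\ge2$ and $E_m>\lambda$. Put
\[
\rho(z)=\sum_{m\in\cM}|z^m| .
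\]
For $|z|\le1$ we have $|z^k|\le\rho$ whenever $k\notin\cC$, and hence $|z|^n\lesssim\rho$.

\subsection{The refined profile}
\begin{proposition}\label{prop:profile}
For some $\beta>0$ there are smooth functions $\Phi(p)\in H^3_\beta$, $\Lambda(p)\in\R$ and $Y(p)\in\R\times\C^3$ of $p=(\nu,z)\in\R\times\C^3$ near $0$, with
\[
\Phi(\nu,0)=\phi^{\lambda+\nu},\quad\Lambda(\nu,0)=\nu,\quad Y(\nu,0)=0,\quad\D_{z_j}\vec\Phi(0)=w_j,
\]
such that the residual $\Res=K(\Phi)+\Lambda\Phi-i\,d\Phi[Y]$ satisfies
\begin{equation}\label{res}
\vec\Res=-\sum_{m\in\cM}\big(z^mF_m+\bar z^m\sigma_1F_m\big)+O_{H^1_\beta}(|p|\rho).
\end{equation}
Moreover,
\begin{equation}\label{Yz}
d(z^m)[Y]=-iE_mz^m+O(|p|\rho),\qquad m\in\cM .
\end{equation}
\end{proposition}

\begin{proof}
Give the monomial $z^k\bar z^l$ the frequency $(k-l)\cdot\Omega$, and call it \emph{admissible} if $k,l\in\cC$. Admissible frequencies lie in $(-\lambda,\lambda)$. We take $\Phi$, $\Lambda$ and $Y=(Y_0,\dots,Y_3)$ to be combinations of admissible monomials, with coefficients depending on $\nu$. In $\Lambda$ and $Y_0$ we allow only the frequency $0$, and in $Y_j$ only the frequency $\Omega_j$. We choose the coefficients degree by degree, so that all admissible Taylor coefficients of $\Res$ vanish.

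The terms of degree zero are given in the statement. Let $\cL_\nu$ be the linearization at $\phi^{\lambda+\nu}$. Let $w_j(\nu)$ be the image of $w_j$ under the Riesz projection of $\cL_\nu$ for a small circle about $\Omega_j$. Then $\cL_\nu w_j(\nu)=\sum_iA_{ij}(\nu)w_i(\nu)$, where $A(0)={\rm diag}(\Omega)$, and $A_{ij}=0$ unless $\Omega_i=\Omega_j$. In degree one we take
\[
\vec\Phi_1=\sum_j\big(z_jw_j(\nu)+\bar z_j\sigma_1\overline{w_j(\nu)}\big),\qquad(Y_1,Y_2,Y_3)=-iA(\nu)z .
\]

Let $\cD_\nu$ be $i$ times differentiation along this linear vector field. It preserves the span of the admissible monomials of a given degree $N$ and frequency $E$, and $\cD_0=E$ on this span. For $N\ge2$, the corresponding part of $\sigma_3\vec\Res=0$ is
\begin{multline*}
(\cL_\nu-\cD_\nu)\vec\Phi_N+\Lambda_N\sigma_3\vec\phi^{\,\lambda+\nu}-iY_{0,N}\D_\nu\vec\phi^{\,\lambda+\nu}\\
-i\sum_j\big(Y_{j,N}w_j(\nu)+\bar Y_{j,N}\sigma_1\overline{w_j(\nu)}\big)=\text{known terms}.
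\end{multline*}
Let $\Pi_E$ be the Riesz projection of $\cL$ at $E$; it is zero if $E$ is not an eigenvalue. We require $\Pi_E\vec\Phi_N=0$. At $\nu=0$ the allowed coefficients of $\Lambda$ and $Y$ parametrize ${\rm Ran}\,\Pi_E$, and $\cL-E$ is invertible on the complementary subspace. This remains true in the weighted spaces for small $\beta$, since $|E|<\lambda$. So the system is uniquely solvable at $\nu=0$, and hence for small $\nu$, with smooth dependence on $\nu$.

The system is invariant under complex conjugation combined with $\sigma_1$. By uniqueness, its solution satisfies the reality conditions implicit in our notation. The construction ends after finitely many steps.

Every monomial which is not admissible is divisible by some $z^m$ or $\bar z^m$ with $m\in\cM$. By Taylor's theorem, it remains for \eqref{res} to find the coefficients of these monomials at $\nu=0$. Set $\nu=0$ and, formally, $\bar z=0$. The frequency restrictions and \eqref{nonres} then leave $\Lambda=Y_0=\bar Y_j=0$ and $Y_j=-i\Omega_jz_j$. So our equations reduce to \eqref{formal}, and $\vec\Phi=\sum_{k\in\cC}z^kw_k$. The coefficient of $z^m$ in $\vec\Res$ is therefore $-F_m$. Conjugation gives the coefficient of $\bar z^m$.

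Finally, each monomial $z^k\bar z^l$ in $d(z^m)[Y]$ has $k\cdot\Omega=E_m+l\cdot\Omega>\lambda$. It is thus $O(|z|\rho)$ if $l\ne0$. By \eqref{nonres}, the terms with $l=0$ come only from $-iA(\nu)z$, and they sum to $-iE_mz^m+O(|\nu|\rho)$. This proves \eqref{Yz}.
\end{proof}

\subsection{The effective equations}
Let $\Pi$ be the Riesz projection of $\cL$ for the eigenvalues $0$ and $\pm\Omega_j$. Let $\psi$ be as in Theorem \ref{thm:main}(A). The implicit function theorem gives $C^1$ functions $\vartheta(t)$ and $p(t)$ with
\begin{equation}\label{decomp}
\psi=e^{i(\lambda t+\vartheta)}\big(\Phi(p)+\eta\big),\qquad\Pi\vec\eta=0,\qquad|p|+\|\eta\|_{H^1}\lesssim\e .
\end{equation}
Substitution in \eqref{NLS} yields
\begin{equation}\label{eta}
i\sigma_3\D_t\vec\eta=(H+\dot\vartheta)\vec\eta+\vec\Res+\vec\Mod+\vec N,
\end{equation}
where
\[
\Mod=(\dot\vartheta-\Lambda)\Phi-i\,d\Phi[\dot p-Y],\qquad N=K(\Phi+\eta)-K(\Phi)-dK(\phi)\eta .
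\]
By (fA),
\[
|N|\lesssim W|\eta|,\quad|\nabla N|\lesssim W(|\eta|+|\nabla\eta|),\qquad W=e^{-\beta|x|}(\e+|\eta|)+|\eta|^2+|\eta|^4 .
\]
Since $\|W\|_{L^{3/2}}\lesssim\e$, we obtain
\begin{equation}\label{Nest}
\|N\|_{L^{6/5}}\lesssim\e\|\eta\|_{L^6},\qquad\|N\|_{W^{1,6/5}}\lesssim\e\|\eta\|_{W^{1,6}} .
\end{equation}

Apply $\Pi\sigma_3$ to \eqref{eta}. At $p=0$, the map $(\dot\vartheta-\Lambda,\dot p-Y)\mapsto\sigma_3\vec\Mod$ is injective and takes values in ${\rm Ran}\,\Pi$. Hence
\begin{equation}\label{mod}
|\dot\vartheta-\Lambda|+|\dot p-Y|\lesssim\rho+\e\|\eta\|_{L^6},\qquad|\dot\vartheta|+|\dot p|\lesssim\e .
\end{equation}
Since $|m|\ge2$, \eqref{Yz} and \eqref{mod} give
\begin{equation}\label{zm}
\frac d{dt}z^m=-iE_mz^m+O\big(\e(\rho+\|\eta\|_{L^6})\big),\qquad m\in\cM .
\end{equation}

\section{Proof of the Main Theorem \ref{thm:main}}\label{sec:proof}
\subsection{Estimation strategy}
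Fix $t_1<\infty$ and a large radius $A$. With all time norms taken over $[0,t_1]$, define
\[
\mathcal Z=\|\rho\|_{L^2_t},\qquad\mathcal N_1=\|\eta\|_{L^2_tW^{1,6}},\qquad\mathcal N_2=A^{-1/2}\|\nabla\eta\|_{L^2_tL^2(A\le|x|\le2A)} .
\]
These quantities are finite. We bound $\mathcal N_1$ and $\mathcal N_2$ in terms of $\e$ and $\mathcal Z$, and then use (FGR) to bound $\mathcal Z$. Constants are independent of $t_1$ and $\e$. They are independent of $A$ unless written $C_A$.

\subsection{Estimate for $\mathcal N_1$}
\begin{proposition}\label{prop:N1}
$\mathcal N_1\lesssim\e+\mathcal Z$.
\end{proposition}
\begin{proof}
By \eqref{res}, \eqref{Nest} and \eqref{mod}, the last three terms of \eqref{eta} are $O(\mathcal Z+\e\mathcal N_1)$ in $L^2_tW^{1,6/5}$.

If $\D_\mu\|Q\|^2>0$, then $P_d\vec\eta=0$. Otherwise $P_d\vec\eta$ has two coordinates $b_\pm$, which satisfy
\[
\dot b_\pm=\pm e_*b_\pm+O(\rho+\e\|\eta\|_{L^6}),\qquad|b_\pm|\lesssim\e .
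\]
Integrate the equation for $b_-$ forward from $0$, and that for $b_+$ backward from $t_1$. This gives $\|b_\pm\|_{L^2_t}\lesssim\e+\mathcal Z+\e\mathcal N_1$.

Theorem \ref{thm:str} now gives the same bound for $\|\eta\|_{L^2_tL^6}$. Apply the theorem again to $\D_j\vec\eta$, noting that $\|[\D_j,\cL]\vec\eta\|_{L^{6/5}}+\|P_d\D_j\vec\eta\|_{L^6}\lesssim\|\eta\|_{L^6}$. We obtain $\mathcal N_1\lesssim\e+\mathcal Z+\e\mathcal N_1$.
\end{proof}

\subsection{Estimate for $\mathcal N_2$}
\begin{proposition}\label{prop:N2}
$\mathcal N_2\lesssim\e+(A^{-1/2}+\e^{1/2})\mathcal Z$.
\end{proposition}
\begin{proof}
Write \eqref{eta} as
\begin{equation}\label{freeeq}
i\D_t\eta=(-\Delta+\lambda+\dot\vartheta)\eta+\mathcal F .
\end{equation}
All terms of $\mathcal F$ other than $N$ have exponentially decaying coefficients. Hence
\[
\|\mathcal F\|_{L^{6/5}(|x|\ge A/2)}\lesssim(A^{-1}+\e)(\rho+\|\eta\|_{L^6}).
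\]
Choose a radial weight $a$ with $a'(r)=a_1(r/A)$. Here $a_1$ is smooth, equals $0$ on $[0,\frac12]$ and $1$ on $[3,\infty)$, and has positive derivative in between. Then $\nabla^2a\ge0$ everywhere, and $\nabla^2a\gtrsim A^{-1}$ for $A\le|x|\le2A$. Also $\Delta^2a=O(A^{-3})$ is supported in $|x|\le3A$. The Morawetz identity gives
\begin{multline*}
\frac d{dt}{\rm Im}\int\bar\eta\,\nabla a\cdot\nabla\eta=2\int\nabla^2a(\nabla\eta,\nabla\bar\eta)-\frac12\int\Delta^2a\,|\eta|^2\\
+O\big(\|\mathcal F\|_{L^{6/5}(|x|\ge A/2)}\|\eta\|_{W^{1,6}}\big).
\end{multline*}
The functional on the left is $O(\e^2)$. By H\"older's inequality, $\int|\Delta^2a||\eta|^2\lesssim A^{-1}\|\eta\|_{L^6}^2$. Integrating in time, we get $\mathcal N_2^2\lesssim\e^2+(A^{-1}+\e)(\mathcal Z^2+\mathcal N_1^2)$. Now use Proposition \ref{prop:N1}.
\end{proof}

\subsection{Estimate for $\mathcal Z$}
\begin{proposition}\label{prop:Z}
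$\mathcal Z^2\lesssim C_A\e^2+\mathcal Z(\mathcal N_2+A^{-1/2}\mathcal N_1)+(A^{-1}+C_A\e)(\mathcal Z^2+\mathcal N_1^2)$.
\end{proposition}
\begin{proof}
Fix a frequency $E>\lambda$ with $\cM_E\ne\emptyset$. For $\theta\in S^2$ put
\[
g^0_\theta=(e^{\kappa\theta\cdot x},0)^T,\qquad g_\theta=g^0_\theta-\cR(\kappa)(1+U\cR(\kappa))^{-1}Ug^0_\theta .
\]
Then $(H-E\sigma_3)g_\theta=0$ and $g_\theta+\cR Ug_\theta=g_\theta^0$. The operators $\cR$ and $U$ are symmetric for the bilinear pairing. So \eqref{LS} and \eqref{amp} give $\int g_\theta\cdot F_m=T_m(\theta)$ for $m\in\cM_E$.

By (FGR) we can integrate $g_\theta$ against smooth functions of $\theta$ dual to the $T_m$. This produces functions $g_m$, $m\in\cM_E$, with
\begin{equation}\label{gm}
(H-E\sigma_3)g_m=0,\qquad|g_m|\lesssim\la x\ra^{-1},\qquad\int g_m\cdot F_{m'}=\delta_{mm'}\quad(m'\in\cM_E).
\end{equation}
The bound follows from stationary phase. Since $\cL-E$ is invertible on ${\rm Ran}\,\Pi$, we also have $\int g_m\cdot\sigma_3w=0$ for $w\in{\rm Ran}\,\Pi$.

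Let $\chi_A=\chi(x/A)$, where $\chi$ is smooth, equals $1$ for $|x|\le1$ and vanishes for $|x|\ge2$. Define
\[
\mathcal J=\sum_{m\in\cM}\bar z^m\int\chi_Ag_m\cdot\sigma_3\vec\eta ,\qquad|\mathcal J|\le C_A\e^2 .
\]
We differentiate using \eqref{eta} and \eqref{zm}. The terms containing $E_m$ cancel, by \eqref{gm}. There remains
\begin{multline*}
i\dot{\mathcal J}=\sum_m\bar z^m\int\Big(\chi_Ag_m\cdot(\vec\Res+\vec\Mod)+g_m\cdot(2\nabla\chi_A\cdot\nabla+\Delta\chi_A)\vec\eta\Big)\\
+O\big(C_A\e(\rho^2+\|\eta\|_{L^6}^2)\big).
\end{multline*}
We estimate the three terms in turn.
\begin{itemize}
\item[(A)] By \eqref{res} and \eqref{gm}, the term with $\Res$ equals $-\sum|z^m|^2+O((A^{-1}+C_A\e)\rho^2)$, plus constant multiples of oscillating products. These are the $\bar z^m\bar z^{m'}$, and the $\bar z^mz^{m'}$ with $E_m\ne E_{m'}$. By \eqref{zm}, the time integral of each such product is $O(\e^2+\e(\mathcal Z^2+\mathcal N_1^2))$.
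\item[(B)] The term with $\Mod$ would vanish if $p=0$ and $\chi_A=1$. By \eqref{mod}, it is $O((A^{-1}+C_A\e)(\rho^2+\|\eta\|_{L^6}^2))$.
\item[(C)] The last term is supported in $A\le|x|\le2A$. In this region $\|g_m\|_{L^2}\lesssim A^{1/2}$ and $\|\eta\|_{L^2}\lesssim A\|\eta\|_{L^6}$. So its time integral is $O(\mathcal Z(\mathcal N_2+A^{-1/2}\mathcal N_1))$.
\end{itemize}
Since $\sum|z^m|^2$ is comparable to $\rho^2$, integration over $[0,t_1]$ proves the proposition.
\end{proof}

\subsection{Closing the estimates}
{\bf Proof of (A).} The three propositions give
\[
\mathcal Z^2\lesssim C_A\e^2+\e\mathcal Z+(A^{-1/2}+C_A\e^{1/2})\mathcal Z^2 .
\]
Choose first $A$ large and then $\e_0$ small. We obtain $\mathcal Z+\mathcal N_1\lesssim\e$, uniformly in $t_1$. This proves the integral bound in (A). Since $z$ is Lipschitz by \eqref{mod}, it follows that $z(t)\to0$.

In \eqref{freeeq} we now have $\|\mathcal F\|_{L^2([0,\infty);W^{1,6/5})}\lesssim\e$. Put $\Theta=\lambda t+\vartheta$. The endpoint Strichartz estimate for $e^{it\Delta}$ shows that $e^{-it\Delta}(e^{i\Theta}\eta)$ converges in $H^1$ to some $\psi_+$, with $\|\psi_+\|_{H^1}\lesssim\e$. In particular $\eta\rightharpoonup0$ and $\|\eta\|\to\|\psi_+\|$. By conservation of mass, $\|\phi^{\lambda+\nu(t)}\|^2$ converges. This is a strictly monotone function of $\nu$, so $\lambda+\nu(t)$ has a limit $\lambda_+$. This proves (A).

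\medskip\nit{\bf Proof of (B).} This follows from (A) and orbital stability; see Section \ref{sec:sol}.

\medskip\nit{\bf Proof of (C).} We use a standard shooting argument. Let $\chi_\pm$ be the eigenfunctions of the linearized flow with growth rates $\pm e_*$, and let $\delta=\|\chi\|_{H^1}>0$. Write $\psi=e^{i(\lambda t+\vartheta)}(\phi+\zeta)$ with ${\rm Re}\la\zeta,i\phi\ra=0$. Let $b_\pm$ be the spectral coordinates of $\zeta$ along $\chi_\pm$. While $\zeta$ is small,
\[
\dot b_\pm=\pm e_*b_\pm+O(\|\zeta\|_{H^1}^2).
\]

The Hessian of $\cS$ at $\phi$ has one negative direction, and its kernel is $\R i\phi$. It is indefinite on the plane spanned by $\chi_\pm$. It is therefore coercive, modulo $i\phi$, on the complementary spectral subspace. Let $|s|\le C_0\delta$. Conservation of $\cS$ then gives $\|\zeta\|_{H^1}\lesssim\delta+|b_+|+|b_-|$.

The equation for $b_-$ and a continuity argument show that $\|\zeta\|_{H^1}\lesssim\delta$ as long as $|b_+|\le\delta$. For small $\delta$, $|b_+|$ is therefore strictly increasing when it first reaches $\delta$. Consider the values of $s\in[-C_0\delta,C_0\delta]$ for which $b_+$ leaves, or starts outside, the interval $(-\delta,\delta)$ on the positive side, and those for which it does so on the negative side. These two sets are disjoint and relatively open. If $C_0$ is large, each contains an endpoint. So some $s$ belongs to neither, and for this $s$ we have $\sup_t\|\zeta\|_{H^1}\lesssim\delta$. \hfill$\square$

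\section{Summary and Discussion}
We have proved the Fermi Golden Rule for the translational modes of a semiclassical soliton, at whatever order it occurs, and have deduced relaxation in the energy space. The nonlinearity and the shape of the potential are prescribed. Only countably many values of $h$ are excluded.

Three questions remain. First, the argument is not quantitative. It gives no lower bound on $\Gamma_E$ or $\e_0$ as $h\to0$, and it does not decide what happens for $h\in\cE$. Second, if $V$ takes negative values, then $-\Delta+V(hx)$ has many bound states. These, and any internal modes of $Q$, give neutral modes which do not come from a broken symmetry, and we have not treated them. Third, we do not know whether the constant $8$ in (VC) marks a real obstruction. It arises because the nonlinear source decays three times as fast as the soliton.

\section{Appendix}
\subsection{The trapped soliton: proof of Proposition \ref{prop:sol}}\label{app:sol}
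We begin with two consequences of the convergence $V_h\to V_0$. Both hold for any family of real functions $\phi$ which converges to $Q$ in $H^2$.

\medskip\nit{\it Uniform inverses.} Suppose that one of \eqref{estm}--\eqref{estb} fails along a sequence $h\to0$. Normalize its left-hand side to be one, and pass to weak limits. The limit lies in the kernel of the corresponding free problem and satisfies the orthogonality conditions, so it is zero by (QA). For \eqref{estb} this uses $\la(L_+^0)^{-1}Q,Q\ra=-\frac12\D_\mu\|Q\|^2\ne0$. Then $B\chi\to0$ in $L^2$. Hence $(-\Delta+\lambda+V_h)\chi\to0$, and so $\chi\to0$ in $H^2$, a contradiction. The same argument shows that $L_+$, compressed to $(\nabla Q)^\perp$, has a uniformly bounded inverse.

\medskip\nit{\it Convergence of spectra.} Off the set $\{E\in\R:|E|\ge\lambda\}$, the resolvent of $\sigma_3(-\Delta+\lambda+V_h)$ and its adjoint converge strongly. Their products with $B$ are compact and converge in norm, locally uniformly in $E$. By the resolvent identity, the Riesz projections of $\cL$ along fixed contours in this region converge in norm to those of $\cL^0$. So the eigenvalues there converge, with multiplicities. The same holds for the eigenvalues of $L_\pm$ below $\lambda$.

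\medskip\nit{\it Existence and uniqueness.} For $|p|\le1$ put $Q_p=Q(\cdot-p)$. We have $K(Q_p)=(V_h-V_0)Q_p\to0$ in $L^2$. The contraction principle gives a unique small $r\perp\nabla Q_p$ such that $\phi=Q_p+r$ solves $K(\phi)=c\cdot\nabla Q_p$ for some $c\in\R^3$. Moreover $r$ and $\D_pr$ tend to zero in $H^2$.

The function $f(\phi^2)$ is uniformly small outside a large ball, and $V_h\ge0$. Comparison and elliptic regularity therefore bound $\phi$ and its derivatives in $X_\beta$ for $\beta<\sqrt\lambda$.

Pairing the equation with $\nabla\phi$ shows that $c=0$ if and only if $\int\nabla V_h\,\phi^2=0$. By \eqref{Vexp},
\[
\tau^{-2}\int\nabla V_h\,\phi^2\to\|Q\|^2V''(0)p\qquad\text{in }C^1(|p|\le1).
\]
So there is a unique zero $p(h)$, and $p(h)\to0$. Every real solution near $Q$ has this form, which proves uniqueness. Part (3) now follows from the first paragraph.

\medskip\nit{\it The operators $L_\pm$.} Only one eigenvalue of $L_-$ lies below some fixed positive number, and $L_-\phi=0$. Hence $L_-\ge0$, with kernel spanned by $\phi$. Differentiation of the soliton equation gives
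\begin{equation}\label{trans}
\begin{gathered}
L_+\D_j\phi=-(\D_jV_h)\phi=O_{L^2}(\tau^2),\\
\la L_+\D_i\phi,\D_j\phi\ra=\frac12\int\D_i\D_jV_h\,\phi^2=\frac{\tau^2}2\big(\|Q\|^2V''_{ij}(0)+o(1)\big).
\end{gathered}
\end{equation}
Let $L_+\chi=F$, and write $\chi=c\cdot\nabla\phi+\chi'$ with $\chi'\perp\nabla\phi$. By \eqref{estp}, $\|\chi'\|_{H^2}\lesssim\|F\|+\tau^2|c|$. Pairing the equation with $\nabla\phi$ and using \eqref{trans}, we get
\begin{equation}\label{Linv}
\|\chi\|_{H^2}\lesssim\|F\|+\tau^{-2}|\la F,\nabla\phi\ra| .
\end{equation}
So $L_+$ is invertible.

Three eigenvalues $\ell$ of $L_+$ tend to zero. For a normalized eigenfunction, the same decomposition gives $\|\chi'\|\lesssim|\ell|+\tau^2$ and
\[
\ell(1+o(1))=\tfrac12\tau^2\big(\|Q\|^2c\cdot V''(0)c+o(1)\big).
\]
These eigenvalues are therefore positive, and $L_+$ has exactly one negative eigenvalue.

\medskip\nit{\it Dependence on parameters.} In the variable $y$ the soliton equation reads
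\[
\phi=(-h^2\Delta_y+\lambda+h^qV)^{-1}f(\phi^2)\phi .
\]
The right-hand side is analytic in $(h,\phi)$ on the weighted space. The linearized equation is given by a compact perturbation of the identity, which is injective because $L_+$ is. The analytic implicit function theorem and uniqueness show that $\phi$ is analytic in $h$. In the variable $x$, it is $C^1$ in $(\lambda,h)$ with values in $H^2$.

Since $\phi\perp\nabla\phi$, \eqref{Linv} bounds $\D_\lambda\phi=-L_+^{-1}\phi$. Its weak limits solve $L_+^0\chi=-Q$, which gives the convergence of the slope.

In the rest of the Appendix a dot denotes $h\D_h$. We have $L_+\dot\phi=-\dot V_h\phi\to0$ in $L^2$. Also
\[
\la\dot V_h\phi,\nabla\phi\ra=-\frac12\int\nabla\dot V_h\,\phi^2=-\frac{2+q}2\,\tau^2V''(0)\int x\phi^2+o(\tau^2)=o(\tau^2),
\]
because $Q$ is even. By \eqref{Linv}, $\dot\phi\to0$ in $H^2$. \hfill$\square$

\subsection{The neutral modes: end of the proof of Proposition \ref{prop:spec}}\label{app:modes}
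Let $E\ne0$ be an eigenvalue of $\cL$, and write an eigenvector as $(P+E\zeta,P-E\zeta)^T$. Then
\begin{equation}\label{Pzeta}
L_+P=E^2\zeta,\qquad L_-\zeta=P .
\end{equation}
So $0\ne P\perp\phi$, and $E^2\la L_-^{-1}P,P\ra=\la L_+P,P\ra$. Hence $E^2$ is real, and we may take $P$ and $\zeta$ real. Also $|{\rm Im}\,E|\le\sup|B|$.

The convergence of spectra in Appendix \ref{app:sol} now accounts for the imaginary eigenvalues away from zero. It also shows that the eigenvalues near zero have total algebraic multiplicity eight. The generalized kernel has dimension two and is as stated, since $L_+$ is invertible and $\la\phi,\D_\lambda\phi\ra\ne0$.

\medskip\nit{\it Asymptotics.} Let $E\ne0$ tend to zero with $h$, and normalize $\|P\|=\|\D_1Q\|$. Write $P=c\cdot\nabla\phi+P'$ with $P'\perp\nabla\phi$, and $\zeta=\zeta'+s\phi$ with $\zeta'\perp\phi$. By \eqref{estm}, $\zeta'$ is bounded in $H^2$. Since $P'\perp\phi$, \eqref{estb} gives
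\[
\|P'\|_{H^2}+|E^2s|\lesssim|E|^2+\tau^2 .
\]
Hence $|c|\to1$. As $L_-^0(x_jQ)=-2\D_jQ$, the function $\zeta'+\frac12(c\cdot x)Q$ tends weakly to zero. Pair the first equation of \eqref{Pzeta} with $\nabla\phi$ and use \eqref{trans}. The result is
\[
E^2c=2\tau^2V''(0)c+o(\tau^2+|E|^2).
\]
So $E^2/\tau^2$ approaches an eigenvalue of $2V''(0)$. In particular $E$ is real, which completes the proof of (2). Moreover $P'=O(\tau^2)$ and $s=O(1)$. With $S=E\zeta/\tau$ we obtain the first two estimates in \eqref{modes}.

For $E>0$ and the eigenvector $w$, we have $\la\sigma_3w,w\ra=4E\la L_-\zeta,\zeta\ra>0$. The operator $\cL$ is symmetric for the form $\la\sigma_3\cdot,\cdot\ra$. So the small positive eigenvalues are semisimple, there are three of them, and the form is positive definite on the sum of their eigenspaces.

This three-dimensional real subspace depends analytically on $h$, and $\cL$ acts on it as an analytic family of symmetric matrices. Rellich's theorem \cite[Chapter II, \S6]{Ka} gives analytic eigenvalues $\Omega_j$ and analytic $\sigma_3$-orthogonal eigenvectors $w_j$ on $(0,h_0)$. We normalize them as above. Orthogonality implies $\la P_i,\zeta_j\ra=0$ for $i\ne j$, and hence $c_i\cdot c_j\to0$. After relabeling, $\Omega_j/\tau\to\omega_j$. Analyticity in $X_\beta$ follows from
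\[
w_j={\rm diag}\big(R_h(\lambda-\Omega_j),R_h(\lambda+\Omega_j)\big)Bw_j .
\]

\medskip\nit{\it Monotonicity.} Drop the index $j$. Differentiating $Hw=\Omega\sigma_3w$ and pairing with $w$ gives
\[
\frac{\dot\Omega}\Omega=\frac{\la\dot Hw,w\ra}{\la Hw,w\ra}=\frac{\la\dot L_+P,P\ra+\tau^2\la\dot L_-S,S\ra}{2\la L_+P,P\ra}.
\]
Here we used $\tau^2\la L_-S,S\ra=\la L_+P,P\ra$. By Proposition \ref{prop:sol}(1), the $\dot L_\pm$ are multiplication operators which are bounded and tend to zero locally uniformly. The functions $P$ and $S$ are bounded in $X_\gamma$; for $S$ this follows from $L_-S=(\Omega/\tau)P$ and \eqref{kernel}. So $\la\dot L_-S,S\ra\to0$.

Freeze the vector $c$, and put $\D_c=c\cdot\nabla$ and
\[
\mathfrak q=\la L_+\D_c\phi,\D_c\phi\ra=\frac12\int\D_c^2V_h\,\phi^2 .
\]
This is comparable to $\tau^2$. By \eqref{modes} and \eqref{trans}, $\la L_+P,P\ra=\mathfrak q+o(\tau^2)$, and
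\[
\la\dot L_+P,P\ra=\la\dot L_+\D_c\phi,\D_c\phi\ra+o(\tau^2)=\dot{\mathfrak q}-2\la L_+\D_c\phi,\D_c\dot\phi\ra+o(\tau^2)=\dot{\mathfrak q}+o(\tau^2).
\]
The integral formula for $\mathfrak q$ gives $\dot{\mathfrak q}=(2+q)\mathfrak q+o(\tau^2)$. Hence $\dot\Omega/\Omega\to1+q/2>0$. \hfill$\square$

\subsection{Decay lemmas: proofs of Lemmas \ref{lem:rellich} and \ref{lem:carl}}\label{app:decay}
\begin{proof}[Proof of Lemma \ref{lem:rellich}]
Put $u=w^{(1)}$. Suppose that $G^{(1)}\in X_\beta$ with $\beta>{\rm Re}\,\kappa$. Its Fourier transform is holomorphic in the tube $|{\rm Im}\,\xi|<\beta$, and it vanishes on the sphere $\{i\kappa\theta\}$.

This sphere is a maximal totally real submanifold of the smooth quadric $\xi\cdot\xi+\kappa^2=0$. The intersection of the quadric with the tube is connected. So the Fourier transform vanishes on this intersection, and $\hat u=\widehat{G^{(1)}}/(\xi\cdot\xi+\kappa^2)$ is holomorphic in the tube. By Plancherel's theorem on the planes ${\rm Im}\,\xi={\rm const}$, we get $u\in H^2_{\beta'}\subset X_{\beta'}$ for every $\beta'<\beta$.

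Now $G^{(1)}=F^{(1)}-V_hu+(Bw)^{(1)}$, and this lies in $X_{\min(3\gamma,\beta'+\delta)}$. Finitely many repetitions prove the lemma.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:carl}]
Let $r=|x|$, $v=e^{\alpha r}u$ and $F=e^{\alpha r}(-\Delta+V_h+s)u$. Let $D=x\cdot\nabla+\frac32$, which is antisymmetric. Then
\[
-\Delta v+(V_h+s-\alpha^2)v+\frac{2\alpha}r\Big(D-\frac12\Big)v=F .
\]
Take the real part of the inner product with $(D-1)v$. The Laplacian contributes nothing, since ${\rm Re}\la-\Delta v,Dv\ra=\|\nabla v\|^2$. For $\tilde v=r^{-1/2}v$ we have $r^{-1/2}Dv=(D+\frac12)\tilde v$. We obtain
\[
\int\Big(\alpha^2-s-V_h-\frac12x\cdot\nabla V_h\Big)|v|^2+2\alpha\|D\tilde v\|^2={\rm Re}\la r^{1/2}F,D\tilde v\ra-\frac12{\rm Re}\la F,v\ra .
\]
The computation is justified by density, since $e^{\alpha r}$ is locally in $H^2$ and $\beta>\alpha$. By \eqref{alpha}, the coefficient of $|v|^2$ is at least $\delta_0+\lambda-s$. The Cauchy--Schwarz inequality completes the proof.
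\end{proof}

\begin{thebibliography}{99}
\bibitem{BC} D. Bambusi and S. Cuccagna, On dispersion of small energy solutions to the nonlinear Klein Gordon equation with a potential, Amer. J. Math. 133 (2011).
\bibitem{Be} M. Beceanu, New estimates for a time-dependent Schr\"odinger equation, Duke Math. J. 159 (2011); arXiv:0909.4029.
\bibitem{BP} V. S. Buslaev and G. S. Perelman, On the stability of solitary waves for nonlinear Schr\"odinger equations, Amer. Math. Soc. Transl. Ser. 2, 164 (1995).
\bibitem{Caz} T. Cazenave, \emph{Semilinear Schr\"odinger Equations}, Courant Lecture Notes 10, 2003.
\bibitem{CHS} O. Costin, M. Huang and W. Schlag, On the spectral properties of $L_\pm$ in three dimensions, Nonlinearity 25 (2012).
\bibitem{Cu01} S. Cuccagna, Stabilization of solutions to nonlinear Schr\"odinger equations, Comm. Pure Appl. Math. 54 (2001).
\bibitem{Cu11} S. Cuccagna, The Hamiltonian structure of the nonlinear Schr\"odinger equation and the asymptotic stability of its ground states, Comm. Math. Phys. 305 (2011).
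\bibitem{CM21} S. Cuccagna and M. Maeda, Coordinates at small energy and refined profiles for the nonlinear Schr\"odinger equation, Ann. PDE 7 (2021).
\bibitem{CMs} S. Cuccagna and M. Maeda, A survey on asymptotic stability of ground states of nonlinear Schr\"odinger equations II, arXiv:2009.00573.
\bibitem{CM24} S. Cuccagna and M. Maeda, On the asymptotic stability of ground states of the pure power NLS on the line at 3rd and 4th order Fermi Golden Rule, arXiv:2405.11763.
\bibitem{CMi} S. Cuccagna and T. Mizumachi, On asymptotic stability in energy space of ground states for nonlinear Schr\"odinger equations, Comm. Math. Phys. 284 (2008).
\bibitem{FW} A. Floer and A. Weinstein, Nonspreading wave packets for the cubic Schr\"odinger equation with a bounded potential, J. Funct. Anal. 69 (1986).
\bibitem{FH} R. Froese and I. Herbst, Exponential bounds and absence of positive eigenvalues for $N$-body Schr\"odinger operators, Comm. Math. Phys. 87 (1982).
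\bibitem{FGJS} J. Fr\"ohlich, S. Gustafson, B. L. G. Jonsson and I. M. Sigal, Solitary wave dynamics in an external potential, Comm. Math. Phys. 250 (2004).
\bibitem{G} Zhou Gang, Perturbation expansion and $N$-th order Fermi Golden Rule of the nonlinear Schr\"odinger equations, arXiv:math/0610381.
\bibitem{GS} Zhou Gang and I. M. Sigal, Relaxation of solitons in nonlinear Schr\"odinger equations with potential, Adv. Math. 216 (2007).
\bibitem{GW} Zhou Gang and M. I. Weinstein, Dynamics of nonlinear Schr\"odinger/Gross-Pitaevskii equations; mass transfer in systems with solitons and degenerate neutral modes, Anal. PDE 1 (2008).
\bibitem{Gr} M. Grillakis, Linearized instability for nonlinear Schr\"odinger and Klein-Gordon equations, Comm. Pure Appl. Math. 41 (1988).
\bibitem{GSS} M. Grillakis, J. Shatah and W. Strauss, Stability theory of solitary waves in the presence of symmetry I, J. Funct. Anal. 74 (1987).
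\bibitem{Ka} T. Kato, \emph{Perturbation Theory for Linear Operators}, Springer, 1976.
\bibitem{Ki} T. Kim, Absence of non-threshold embedded eigenvalues for nonlinear Schr\"odinger equations, arXiv:2610.26111.
\bibitem{KM} M. Kowalczyk and Y. Martel, Kink dynamics under odd perturbations for $(1+1)$-scalar field models with one internal mode, preprint (2022).
\bibitem{Kw} M. K. Kwong, Uniqueness of positive solutions of $\Delta u-u+u^p=0$ in $\R^n$, Arch. Rational Mech. Anal. 105 (1989).
\bibitem{LY} D. Li and K. Yang, On the gap property of a linearized NLS operator, arXiv:2110.14393.
\bibitem{Ma} Y. Martel, Asymptotic stability of small standing solitary waves of the one-dimensional cubic-quintic Schr\"odinger equation, Invent. Math. 237 (2024).
\bibitem{Oh} Y.-G. Oh, Stability of semiclassical bound states of nonlinear Schr\"odinger equations with potentials, Comm. Math. Phys. 121 (1989).
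\bibitem{Sc} W. Schlag, Stable manifolds for an orbitally unstable nonlinear Schr\"odinger equation, Ann. of Math. 169 (2009).
\bibitem{Si} I. M. Sigal, Non-linear wave and Schr\"odinger equations I, Comm. Math. Phys. 153 (1993).
\bibitem{SW} A. Soffer and M. I. Weinstein, Resonances, radiation damping and instability in Hamiltonian nonlinear wave equations, Invent. Math. 136 (1999).
\bibitem{TY} T.-P. Tsai and H.-T. Yau, Asymptotic dynamics of nonlinear Schr\"odinger equations: resonance-dominated and dispersion-dominated solutions, Comm. Pure Appl. Math. 55 (2002).
\bibitem{W85} M. I. Weinstein, Modulational stability of ground states of nonlinear Schr\"odinger equations, SIAM J. Math. Anal. 16 (1985).
\bibitem{W86} M. I. Weinstein, Lyapunov stability of ground states of nonlinear dispersive evolution equations, Comm. Pure Appl. Math. 39 (1986).
\end{thebibliography}
\end{document}
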